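\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ce}{\mathcal{C}^*_{\exp}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\od}[1]{\langle #1\rangle}

\title{Exponential-constructible functions at integers and primes}
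\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Complete exponential sums modulo a power $Q$ of a prime $p$ are exponential-constructible functions of their parameters. We estimate incomplete sums of all such functions, in every $P$-minimal structure on $\Q_p$ and uniformly in definable families.

For each $k\geqslant1$, sums over intervals, bilinear sums and sums over primes cancel once their length exceeds $Q^{1/(k+1)+\varepsilon}$, unless the function correlates with a Dirichlet character times a polynomial phase of degree at most $k$. The exponent $1/(k+1)$ is optimal. We also prove that these functions, without exception, are orthogonal to the M\"obius function up to $Q^\varepsilon$. Neither analyticity nor definable Skolem functions are assumed.
\end{abstract}

\maketitle

\section{Introduction}

Stability under integration describes complete exponential sums modulo powers of $p$: however singular the data, the sum is an exponential-constructible function of its parameters. In number theory this function is usually summed once more, over a short interval or over the primes. Those sets are not definable, so integration theory does not apply to them. This paper shows that $P$-minimality nevertheless controls such sums, in optimal ranges.

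The introduction has three parts. The first describes the functions, the second discusses earlier work and the obstructions to cancellation, and the third states the theorems.

\subsection{Complete sums and the algebra $\Ce$}
An expansion of the field $\Q_p$ is \emph{$P$-minimal} if, in every elementarily equivalent structure, all definable subsets of the line are semi-algebraic \cite{HM}. The semi-algebraic and sub-analytic structures are examples \cite{DHM}, as is every structure between them. We fix such a structure and add the value group $\Z$ as a second sort. Definable sets may use parameters.

Put $e(\theta)=\exp(2\pi i\theta)$ and $\T=\Q_p/\Z_p$. Let $\psi$ be the character of $\Q_p$ with kernel $\Z_p$ that agrees with $e$ on $\Z[1/p]$. We also view $\psi$ as an injective character of $\T$. A subset of $X\times\T$ is called definable if its preimage in $X\times\Q_p$ is definable.

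\begin{definition}
For a definable set $X$, let $\Ce(X)$ be the $\C$-algebra generated by
\begin{itemize}
\item[(i)] the functions $\alpha$ and $p^\alpha$, for definable $\alpha\colon X\to\Z$;
\item[(ii)] the functions $x\mapsto\sum_{a\in A_x}\psi(a)$, for definable $A\subseteq X\times\T$ with fibers of bounded finite size.
\end{itemize}
\end{definition}

This algebra contains the exponential*-constructible functions of Chambille, Cubides Kovacsics and Leenknegt \cite{CCL}, who introduced generators of type (ii) in order to integrate without Skolem functions. In particular it contains the constructible functions of Denef \cite{Den} and the exponential-constructible functions of Cluckers and Loeser \cite{CL}.

\begin{definition}
Let $F\in\Ce(S\times\Z_p)$ and let $Q\geqslant p$ be a power of $p$. A \emph{specialization of $F$ of modulus $Q$} is a function $f=\lambda F(s,\cdot)$, with $s\in S$ and $\lambda\in\C$, that is constant on cosets of $Q\Z_p$ and satisfies $|f|\leqslant1$.
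\end{definition}

\begin{example}\label{ex:sums}
Let $g_1,\dots,g_r,h\in\Z[x,y_1,\dots,y_d]$ and consider
\[
x\longmapsto\sum_{\substack{y\in(\Z/Q\Z)^d\\ g_1(x,y)\equiv\dots\equiv g_r(x,y)\equiv0}}e\big(h(x,y)/Q\big).
\]
This is $Q^d$ times the integral of $\psi(h/Q)$ over a semi-algebraic set. Divide it by its largest absolute value. By stability under integration \cite{CL}, the functions so obtained, for all $Q$ and all polynomials of bounded degree, are specializations of a single $F$. No smoothness is required. In the sub-analytic structure one also obtains Dirichlet characters modulo $Q$ and the functions $\psi(g(x)/Q)$ with $g$ analytic.
\end{example}

\subsection{Incomplete sums}
For a large \emph{prime} modulus $q$ there is a general theory. Fouvry, Kowalski and Michel \cite{FKM} proved that isotypic $\ell$-adic trace functions of bounded conductor cancel over the primes up to $q^{3/4+\varepsilon}$, unless they are proportional to a product of a multiplicative and an additive character. They also proved an inverse theorem for Gowers norms in which the only obstructions are polynomial phases \cite{FKM2}. Both results rest on Deligne's theorem.

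For high powers of a fixed prime, the method of Postnikov \cite{Pos} and Gallagher \cite{Gal} applies to phases with a sufficiently explicit power series. Mili\'cevi\'c \cite{Mil} developed exponent pairs for a class of such phases. Liu, Shparlinski and Zhang \cite{LSZ} treated classical Kloosterman sums at prime arguments, using their explicit evaluation. We know of no earlier result that covers the general sum of Example \ref{ex:sums}.

Two kinds of functions show no cancellation. The function $\psi(x^k/Q)$ is nearly constant on integers much smaller than $Q^{1/k}$. A Dirichlet character factors as $\chi(mn)=\chi(m)\chi(n)$, so it does not cancel in bilinear sums. We measure the distance from these examples as follows.

\begin{definition}
For a locally constant $f\colon\Z_p\to\C$ and $k\geqslant1$, put
\[
\cor_k(f)=\sup_R\Big|\int_{\Z_p}f(x)\psi(R(x))\,|dx|\Big|,\qquad
\cor_k^\times(f)=\sup_{\chi,R}\Big|\int_{\Z_p^\times}f(x)\chi(x)\psi(R(x))\,|dx|\Big|.
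\]
Here $R\in\Q_p[x]$ has degree at most $k$, and $\chi$ is a continuous character of $\Z_p^\times$.
\end{definition}

\subsection{Statement of the main results}
Fix $F\in\Ce(S\times\Z_p)$ and $k\geqslant1$. Constants implied by $\ll$ and $O(\cdot)$ may depend on $p$, on $k$ and on the definable families under consideration. They do not depend on the specialization or its modulus. The exponent $\delta\in(0,1]$ depends only on $k$.

\begin{customthm}{A}
Let $f$ be a specialization of $F$ of modulus $Q$. For every interval $I$ of $N$ consecutive integers and every $P\in\R[x]$ of degree at most $k$,
\[
\sum_{m\in I}f(m)e(P(m))\ll N\Big(\cor_k(f)+\frac{Q^{1/(k+1)}}{N}\Big)^{\delta}.
\]
\end{customthm}

\begin{customthm}{B}
Let $f$ be a specialization of $F$ of modulus $Q$, and let $M,L,N\geqslant1$. For all complex sequences $(a_m)_{m\leqslant M}$ and $(b_n)_{n\leqslant L}$ supported on positive integers prime to $p$,
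\[
\sum_{mn\leqslant N}a_mb_nf(mn)\ll\|a\|_2\|b\|_2\sqrt{ML}\,\Big(\cor_k^\times(f)+\frac{Q^{1/(k+1)}}{ML}+\frac1M+\frac1L\Big)^{\delta}.
\]
\end{customthm}

Let $\Lambda$ and $\mu$ be the von Mangoldt and M\"obius functions. The estimate for primes follows quickly from Theorems A and B, so we derive it here.

\begin{customthm}{C}
Let $f$ be a specialization of $F$ of modulus $Q$. For all $N\geqslant2$,
\[
\sum_{m\leqslant N}\Lambda(m)f(m)\ll N(\log N)^4\Big(\cor_k^\times(f)+\frac{Q^{1/(k+1)}}{N}\Big)^{\delta}.
\]
\end{customthm}

\begin{proof}
Call the last bracket $\varepsilon$, so that $\varepsilon\geqslant1/N$. We may assume $\varepsilon\leqslant1$. Powers of $p$ contribute $O(\log N)$, so we may also assume that $F$ vanishes for $x\notin\Z_p^\times$. Then $\cor_k(f)\leqslant\cor_k^\times(f)$. Put $U=\varepsilon^{-1/4}\leqslant N^{1/4}$. Vaughan's identity \cite[\S13.4]{IK} bounds the sum by a constant times
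\[
U+\log N\sum_{d\leqslant U^2}\ \max_{I\subseteq[1,N/d]}\Big|\sum_{m\in I}f(dm)\Big|
+\Big|\sum_{\substack{m,n>U\\ mn\leqslant N}}\Lambda(m)b_nf(mn)\Big|,
\]
where $I$ runs over intervals and $|b_n|$ is at most the number of divisors of $n$.

Let $\delta$ be valid in Theorems A and B. In the second term only $d$ prime to $p$ contribute. Theorem A, applied to $F(s,dx)$ with $d$ as an extra parameter, bounds each maximum by $O(\varepsilon^{\delta/2}N/d)$. Split the third term into $O(\log^2N)$ blocks $M/2<m\leqslant M$, $L/2<n\leqslant L$, with $M,L>U$ and $ML\leqslant4N$. On each block the product of the two $\ell^2$-norms is $O(\sqrt{ML}\log^2N)$. By Theorem B, the block contributes $O(N\varepsilon^{\delta/4}\log^2N)$. This proves the theorem with exponent $\delta/4$.
\end{proof}

The exponent $1/(k+1)$ cannot be lowered in any of these theorems. Indeed, for $f(x)=\psi(x^{k+1}/Q)$ both correlations are $O(Q^{-c})$ with $c>0$, by Proposition \ref{prop:analytic} below. Yet $\operatorname{Re}f(m)\geqslant1/2$ for $0\leqslant m\leqslant Q^{1/(k+1)}/10$.

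The last theorem has no exceptional functions at all.

\begin{customthm}{D}
Fix $A>0$. As $N\to\infty$,
\[
\sum_{m\leqslant N}\mu(m)f(m)=o(N),
\]
uniformly over all specializations $f$ of $F$ of modulus at most $N^A$.
\end{customthm}

In particular, every normalized sum from Example \ref{ex:sums} is orthogonal to $\mu$ on $[1,Q^\varepsilon]$, uniformly in the coefficients of the polynomials. Section \ref{sec:equi} gives another application, to orbits of polynomial maps at prime times.

\begin{remark}
The prime $p$ is fixed throughout, and Theorem D gives no rate of decay. For special phases, such as those in \cite{Pos,Gal,LSZ}, cancellation is known in ranges shorter than every power of $Q$. We do not improve those ranges. We neither use nor address the normal form conjecture of \cite{CCL}.
\end{remark}

The key step is an exact scaling law for finite differences of definable maps $\Z_p\to\T$ (Proposition \ref{prop:regular}). It replaces the Taylor approximation available in analytic and Hensel minimal structures \cite{CHRV}. Generic differentiability, which is known in $P$-minimal structures \cite{KL,Joh}, is a local statement and would not suffice. Multiplicative characters are detected by a functional equation, so the logarithm need not be definable.

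Section \ref{sec:prelim} contains the model-theoretic input. Sections \ref{sec:diff} and \ref{sec:form} establish the scaling law and the resulting local form of specializations. Theorems A, B and D are proved in Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:D}.

\section{Preliminaries on balls and definable families}\label{sec:prelim}

A \emph{ball of radius $\gamma$} is a set $B_\gamma(x)=x+p^\gamma\Z_p$, with $x\in\Z_p$ and $\gamma\geqslant0$. Thus a larger radius means a smaller ball.

Darni\`ere and Halupczok \cite[Theorem 4.1]{DH} proved the following theorem under an extra hypothesis, which Cubides Kovacsics and Delon removed \cite[Theorem (C)]{CD}.

\begin{theorem}[Relative $P$-minimality]\label{thm:rel}
Let $K$ be a $P$-minimal field with value group $\Gamma$. Then every definable subset of $K\times\Gamma^m$ is definable, with parameters, in the pure valued field.
\end{theorem}

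We use it in the following form.

\begin{lemma}\label{lem:const}
Let $X\subseteq S\times\Z_p\times\Z^m$ be definable. For all $s\in S$ and $\beta\geqslant0$, the map $x\mapsto X_{s,x}\subseteq\Z^m$ is constant on all but $O(1)$ balls of radius $\beta$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:rel} holds in all elementary extensions. By compactness, finitely many formulas of the pure valued field define all the sets $X_s$, for suitable parameters. Eliminate the field quantifiers from these formulas \cite{Den,Pas}. We find that $X_{s,x}$ depends only on the classes of $g_1(x),\dots,g_t(x)$ modulo multiplication by $1+p^r\Z_p$. Here the $g_i$ are polynomials depending on $s$, while $r\geqslant1$, $t$ and the degrees are bounded independently of $s$. Zero polynomials may be discarded.

These classes are constant on $B_\beta(x_0)$ unless some $g_i$ has a root $\alpha\in\overline{\Q}_p$ with $\ord(x_0-\alpha)>\beta-r$. Each root excludes at most $p^r$ balls.
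\end{proof}

For $a\in\T$, let $\od a$ be the order of $a$. Then
\[
\od{a+b}\leqslant\max(\od a,\od b),\qquad\od{p^ja}=\max(1,p^{-j}\od a).
\]
If $\od a=p^j$ and $\tilde a\in\Q_p$ lifts $a$, put
\[
\rho_m(a)=\big(j,\ p^j\tilde a\bmod p^{\min(j,m)}\big)\in\Z\times\{0,\dots,p^m-1\}.
\]
For fixed $m\geqslant1$ this map is definable, and
\begin{equation}\label{eq:rho}
\rho_m(a)=\rho_m(b)\quad\Longrightarrow\quad\od a=\od b\ \text{ and }\ \od{a-b}\leqslant\max(1,p^{-m}\od a).
\end{equation}

\section{Auxiliary results on finite differences of phases}\label{sec:diff}

A \emph{phase} is a definable map with values in $\T$. For a ball $B$ of radius $\gamma$ and a map $\varphi\colon B\to\T$, write $\Delta_h\varphi(x)=\varphi(x+h)-\varphi(x)$ and
\[
D_i(\varphi,B)=\sup\big\{\od{\Delta_{h_1}\cdots\Delta_{h_i}\varphi(x)}:x\in B,\ h_1,\dots,h_i\in p^\gamma\Z_p\big\}.
\]
Clearly $D_{i+1}\leqslant D_i$. We say that $\varphi$ has \emph{degree at most $k$} on $B$ if $D_{k+1}(\varphi,B)=1$.

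Suppose that $\varphi$ is locally constant. Put $h=p^\gamma$ and let $\tau$ be translation by $h$. In the supremum we may restrict the increments to positive integer multiples of $h$. Since $\Delta_{jh}=(1+\tau+\dots+\tau^{j-1})\Delta_h$, we get
\begin{equation}\label{eq:single}
D_i(\varphi,B)=\max_{x\in B}\od{\Delta_h^i\varphi(x)}.
\end{equation}
If $\varphi$ also has degree at most $k$ on $B$, then for $x_0\in B$ Newton's formula gives
\begin{equation}\label{eq:newton}
\varphi(x_0+ht)=\sum_{i=0}^k\binom ti\Delta_h^i\varphi(x_0)\qquad(t\in\Z_p).
\end{equation}
So $\varphi$ is then the reduction modulo $\Z_p$ of a polynomial of degree at most $k$.

\begin{definition}
Let $B$ be a ball of radius $\beta$. A map $\varphi\colon B\to\T$ is \emph{$r$-regular} if it is locally constant and
\[
D_i(\varphi,B')=\max\big(1,\ p^{-i(\gamma-\beta)}D_i(\varphi,B)\big)
\]
for all $1\leqslant i\leqslant r$, all $\gamma\geqslant\beta$ and all balls $B'\subseteq B$ of radius $\gamma$.
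\end{definition}

Regularity passes to sub-balls, and it is preserved by substitutions $x\mapsto ux$ with $u\in\Z_p^\times$. For $i<r$ it implies
\begin{equation}\label{eq:gap}
D_{i+1}(\varphi,B')\leqslant\max\big(1,\ p^{-(\gamma-\beta)}D_i(\varphi,B')\big).
\end{equation}

\begin{proposition}\label{prop:regular}
Let $\varphi$ be a phase on $S\times\Z_p$ and fix $r\geqslant1$. For all $s\in S$ and $\beta\geqslant0$, the map $\varphi_s=\varphi(s,\cdot)$ is $r$-regular on all but $O(1)$ balls of radius $\beta$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:const} to the definable sets
\[
\{(s,x,\gamma,j):\gamma,j\geqslant0,\ D_i(\varphi_s,B_\gamma(x))\leqslant p^j\},\qquad1\leqslant i\leqslant r.
\]
Let $B_0$ be a ball, of radius $\beta_0$, on which all their fibers are constant. For $B'\subseteq B_0$, the quantity $D_i(\varphi_s,B')$ then depends only on the radius $\gamma$ of $B'$. Call it $D_i(\gamma)$.

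Since $\T$ is countable, some fiber of $\varphi_s$ in $B_0$ is infinite. This fiber is semi-algebraic, so it contains a ball. Hence $D_1(\gamma)=1$ for large $\gamma$, and $\varphi_s$ is locally constant on $B_0$.

Next apply Lemma \ref{lem:const} to the graphs of the maps $x\mapsto\rho_{i+1}(\Delta_h^i\varphi_s(x))$, with $(s,h)\in S\times\Z_p$ as the parameter. We obtain a constant $c$ such that each of these maps is non-constant on fewer than $p^c$ balls of any given radius.

Let $\gamma\geqslant\beta_0+c$, $h=p^\gamma$ and $g=\Delta_h^i\varphi_s$. There is a ball $B'\subseteq B_0$ of radius $\gamma$ on which $\rho_{i+1}(g)$ is constant. By \eqref{eq:rho} and \eqref{eq:single}, everywhere on $B'$ we have
\[
\od g=D_i(\gamma),\qquad\od{\Delta_hg}\leqslant\max\big(1,p^{-i-1}D_i(\gamma)\big).
\]
Write $(1+\tau+\dots+\tau^{p-1})^i=p^i+V(\tau)(\tau-1)$ with $V\in\Z[\tau]$. Then
\[
\Delta_{ph}^i\varphi_s=p^ig+V(\tau)\Delta_hg.
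\]
If $D_i(\gamma)\leqslant p^i$, both terms vanish on $B'$. Otherwise the first term has order $p^{-i}D_i(\gamma)$ and the second has smaller order. In both cases \eqref{eq:single} gives
\[
D_i(\gamma+1)=\max\big(1,p^{-i}D_i(\gamma)\big).
\]
Thus $\varphi_s$ is $r$-regular on every sub-ball of $B_0$ of radius $\beta_0+c$. Taking $\beta_0=\beta-c$ proves the proposition for $\beta\geqslant c$. For $\beta<c$ there are fewer than $p^c$ balls in all.
\end{proof}

\begin{lemma}\label{lem:mean}
Let $\varphi$ be $2$-regular on $B$ and let $B'\subsetneq B$ be a ball. Then either $\varphi$ is constant on $B'$, or $\int_{B'}\psi(\varphi(x))\,|dx|=0$.
\end{lemma}

\begin{proof}
Let $B'$ have radius $\gamma$, and suppose that $D_1(\varphi,B')=p^j>1$. On each sub-ball of radius $\gamma+j-1$ we have $D_1=p$, and hence $D_2=1$ by \eqref{eq:gap}. By \eqref{eq:newton}, on such a sub-ball $\psi(\varphi)$ is a constant multiple of a non-constant additive character. Its integral is therefore zero.
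\end{proof}

\section{Auxiliary results on the local form of specializations}\label{sec:form}

We first express the generators of type (ii) through phases. This needs no Skolem functions, because a phase is not required to lift definably to $\Q_p$.

\begin{lemma}\label{lem:phases}
Every $F\in\Ce(X)$ is a finite sum $\sum_ih_i\psi(\varphi_i)$, where each $\varphi_i$ is a phase and each $h_i\colon X\to\C$ factors through a definable map from $X$ to a power of $\Z$.
\end{lemma}

\begin{proof}
Sums of this form make up an algebra, and they can be glued along finite definable partitions of $X$. So it suffices to treat $\sum_{a\in A_x}\psi(a)$ when every $A_x$ has exactly $\kappa\geqslant1$ elements. We use induction on $\kappa$.

Put $m=\ord(\kappa)+1$, and for $a\in A_x$ put $z(a)=\kappa a-\sum_{b\in A_x}b$. Suppose first that $\rho_m(z(a))$ is not constant on $A_x$. The elements at which it is lexicographically least form a proper non-empty subset, definable uniformly in $x$. The induction hypothesis applies to this subset and to its complement.

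Now suppose that $\rho_m(z(a))$ is constant, and put $D=\od{z(a)}$. Since $\sum_bz(b)=0$, we have $\kappa z(a)=\sum_b(z(a)-z(b))$. By \eqref{eq:rho},
\[
\max(1,p^{1-m}D)\leqslant\max(1,p^{-m}D).
\]
Hence $D\leqslant p^{m-1}$, and \eqref{eq:rho} shows that $z$ is constant on $A_x$. So $A_x$ lies in a coset of the finite group $H=\{a\in\T:\kappa a=0\}$.

After a further finite partition, all the sets $A_x$ are translates of one set $A_0\subseteq H$. If a non-zero translation preserves $A_0$, then the character sum over $A_x$ is zero. Otherwise there is a unique $\varphi(x)$ with $A_x=\varphi(x)+A_0$. Then $\varphi$ is a phase, and the sum equals $\psi(\varphi(x))\sum_{a\in A_0}\psi(a)$.
\end{proof}

\begin{proposition}\label{prop:form}
Let $F\in\Ce(S\times\Z_p)$ and fix $r\geqslant2$. There are finitely many phases $\varphi_i$ on $S\times\Z_p$ with the following property. Let $f=\lambda F(s,\cdot)$ be a specialization of modulus $Q$, and let $w\geqslant1$. On all but $O(1)$ balls $B$ of radius $w$ we have
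\[
f=\sum_{i\in J_B}c_i\,\psi(\varphi_{i,s})
\]
for a set of indices $J_B$ and constants $c_i=c_i(B)$, such that for all $i\in J_B$:
\begin{itemize}
\item[(a)] $\varphi_{i,s}$ is $r$-regular on $B$;
\item[(b)] $c_i=p^w\int_Bf\,\overline{\psi(\varphi_{i,s})}\,|dx|$, and in particular $|c_i|\leqslant1$;
\item[(c)] $D_1(\varphi_{i,s},B)\leqslant Q$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $F$ as in Lemma \ref{lem:phases}, and let $B^+\supseteq B$ be the ball of radius $w-1$. By Lemma \ref{lem:const} and Proposition \ref{prop:regular}, for all but $O(1)$ balls $B$, the functions $h_i(s,\cdot)$ are constant on $B^+$ and all the maps $\varphi_{i,s}$ and $\varphi_{i,s}-\varphi_{j,s}$ are $r$-regular on $B^+$.

Combine the terms whose phases differ by a constant on $B$. The remaining functions $\psi(\varphi_{i,s})$ are orthogonal on $B$ by Lemma \ref{lem:mean}. This gives (a) and (b). Discard the terms with $c_i=0$.

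Let $\gamma=\max(w,\log_pQ)$, so that $f$ is constant on the sub-balls of radius $\gamma$. If $\varphi_{i,s}$ were non-constant on one of them, it would be non-constant on all of them, by regularity. Then (b) and Lemma \ref{lem:mean} would give $c_i=0$. Hence $D_1(\varphi_{i,s},B)\leqslant p^{\gamma-w}\leqslant Q$.
\end{proof}

\section{Cancellation in sums over intervals}\label{sec:A}

\subsection{The proof of Theorem A}
Following Postnikov, we pass to progressions on which a phase is a polynomial. Regularity lets us prescribe both the degree of this polynomial and the size of its leading denominator. Put $\delta_k=1/(k2^k)$.

\begin{lemma}\label{lem:weyl}
Let $\varphi$ be $(k+2)$-regular on a ball $B$ of radius $\beta$, with $D_1(\varphi,B)\leqslant Q$. Let $w\geqslant k+1$, and suppose that $\varphi$ does not have degree at most $k$ on the sub-balls of radius $\beta+2w$. Then for every interval $I$ of integers and every $P\in\R[x]$ of degree at most $k$,
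\[
\sum_{m\in I\cap B}\psi(\varphi(m))e(P(m))\ll\#(I\cap B)\,p^{-\delta_kw}+Q^{1/(k+1)}p^{2w}.
\]
\end{lemma}

\begin{proof}
Write $D_i(\gamma)$ for the value of $D_i$ on sub-balls of radius $\gamma$. Since $D_{k+1}(\beta+2w)>1$, regularity gives $D_{k+1}(\beta+w)>p^w$. Let $\gamma$ be least with $T:=D_{k+1}(\gamma)\leqslant p^w$. Then $\gamma>\beta+w$ and $T\geqslant p^{w-k}>1$. By \eqref{eq:gap}, $D_{k+2}(\gamma)=1$. Moreover
\[
p^{(k+1)(\gamma-\beta)}=D_{k+1}(\beta)/T\leqslant Q.
\]
So $B$ has at most $Q^{1/(k+1)}$ sub-balls of radius $\gamma$.

On one of them write $m=m_0+p^\gamma t$. By \eqref{eq:newton}, the summand equals $e(R(t))$, where $R\in\R[t]$ has degree $k+1$ and leading coefficient $b/(k+1)!$, and $b$ is rational with exact denominator $T$. Cut the range of $t$ into blocks of length $H=T^2$, leaving fewer than $p^{2w}$ terms over. For the sum $\Sigma$ over one block, Weyl differencing \cite[\S8.2]{IK} gives
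\[
|\Sigma|^{2^k}\ll H^{2^k-k-1}\sum_{|h_1|,\dots,|h_k|<H}\min\big(H,\ \|bh_1\cdots h_k\|_{\R/\Z}^{-1}\big).
\]
If $T$ divides $h_1\cdots h_k$, then some $h_j$ is divisible by a power of $p$ that is at least $T^{1/k}$. This holds for a proportion $O(T^{-1/k})$ of the tuples. For the other tuples the minimum is at most $T$. Hence $\Sigma\ll HT^{-\delta_k}$. Summing over blocks and sub-balls proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $\varepsilon=\cor_k(f)+Q^{1/(k+1)}/N$. Let $w\geqslant k+1$ and apply Proposition \ref{prop:form} with $r=k+2$. The excluded balls contribute $O(Np^{-w}+1)$. Consider a term $c_i\psi(\varphi_{i,s})$ on one of the other balls $B$.

Suppose that $\varphi_{i,s}$ has degree at most $k$ on the $p^{2w}$ sub-balls $B'$ of radius $3w$. The indicator function of a ball is an average of linear phases:
\begin{equation}\label{eq:indicator}
\mathbf 1_{B_\gamma(x_0)}(x)=p^{-\gamma}\sum_{j\bmod p^\gamma}\psi\big(j(x-x_0)/p^\gamma\big).
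\end{equation}
Hence $|\int_{B'}f\,\overline{\psi(\varphi_{i,s})}\,|dx||\leqslant\cor_k(f)$. By part (b) of Proposition \ref{prop:form}, $|c_i|\leqslant p^{3w}\cor_k(f)$.

Lemma \ref{lem:weyl} applies to every other term. Summing over the at most $p^w$ balls, we find
\[
\frac1N\sum_{m\in I}f(m)e(P(m))\ll p^{-\delta_kw}+p^{3w}\varepsilon.
\]
Take $w$ largest with $p^{4w}\varepsilon\leqslant1$. If this $w$ is smaller than $k+1$, then $\varepsilon\gg1$ and the theorem is trivial. Otherwise it follows with $\delta=\delta_k/4$.
\end{proof}

\subsection{Correlations of analytic phases}
The next result bounds the correlations in concrete cases. A function is \emph{analytic} on a ball if it is given there by one convergent power series. For a ball $B=B_\gamma(x_0)\subseteq\Z_p^\times$ with $\gamma\geqslant2$, put $\log_B(x)=\log(x/x_0)$. On $B$, every continuous character of $\Z_p^\times$ is a constant times $\psi(z\log_B)$, for some $z\in\Q_p$.

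\begin{proposition}\label{prop:analytic}
Let $g$ be analytic on a ball $B$, and put $f_z=\mathbf 1_B\,\psi(zg)$ for $z\in\Q_p^\times$.
\begin{itemize}
\item[(i)] If $g$ is not a polynomial of degree at most $k$, then $\cor_k(f_z)\ll|z|_p^{-c}$.
\item[(ii)] If $B\subseteq\Z_p^\times$ has radius at least $2$ and $g$ is not in the $\Q_p$-span of $\log_B,1,x,\dots,x^k$, then $\cor_k^\times(f_z)\ll|z|_p^{-c}$.
\end{itemize}
Here $c>0$ and the implied constants depend on $g$ and $k$.
\end{proposition}

\begin{proof}
We work in the sub-analytic structure and prove (ii). For (i), omit the logarithm. We must bound $\int_B\psi(\Phi)\,|dx|$, where
\[
\Phi=zg+z_0\log_B+z_1x+\dots+z_kx^k.
\]
For $w$ greater than the radius of $B$, let $\nu(w)$ be the maximum of $\min_{x,y\in B'}\ord(\Phi(x)-\Phi(y))$, taken over all coefficient vectors of norm $1$ and all sub-balls $B'$ of radius $w$. No such $\Phi$ is constant on a ball, so $\nu(w)$ is finite by compactness. The function $\nu$ is definable, hence Presburger definable \cite{Clu}. So $\nu(w)\leqslant Cw$ for some $C>0$.

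Take $w$ largest with $p^{Cw}<|z|_p$, where we may assume that $|z|_p$ is large. The coefficient vector of our $\Phi$ has norm at least $|z|_p$, so $\Phi$ is non-constant modulo $\Z_p$ on every sub-ball of radius $w$. Apply Proposition \ref{prop:regular} at radius $w-1$, with the coefficients as parameters. By Lemma \ref{lem:mean}, the integral vanishes on all but $O(1)$ sub-balls of radius $w$. Hence it is $O(p^{-w})$.
\end{proof}

\section{Cancellation in bilinear sums}\label{sec:B}

Given $M,L,N$, let $\cB(G)$ be the least constant such that
\[
\Big|\sum_{mn\leqslant N}a_mb_nG(mn)\Big|\leqslant\cB(G)\,\|a\|_2\|b\|_2\sqrt{ML}
\]
for all sequences as in Theorem B. This is a seminorm in $G$, it is at most $\sup|G|$, and it does not change when $G$ is multiplied by a character of $\Z_p^\times$. Put
\[
E=\frac{Q^{1/(k+1)}}{ML}+\frac1M+\frac1L.
\]

\subsection{Exceptional phases}
Let $B\subseteq\Z_p^\times$ be a ball. We call $\varphi\colon B\to\T$ \emph{$k$-exceptional} if $\psi(\varphi)$ is a constant multiple of $\chi\,\psi(R)$ on $B$, for a continuous character $\chi$ of $\Z_p^\times$ and some $R\in\Q_p[x]$ of degree at most $k$. This property passes to sub-balls. The next lemma expresses it by a first-order condition. Write
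\[
\varphi^u(x)=\varphi(ux)-\varphi(x).
\]

\begin{lemma}\label{lem:exc}
Let $B\subseteq\Z_p^\times$ have radius $\gamma\geqslant2$, let $\varphi\colon B\to\T$ be locally constant, and let $\ord(u-1)=\gamma$. Then $\varphi$ is $k$-exceptional if and only if $\varphi^u$ has degree at most $k$ on $B$.

If these conditions hold and $D_1(\varphi,B)\leqslant Q$, then one can choose $\chi$ and $R$ so that the conductor of $\chi$ and the $p$-adic absolute values of the coefficients of $R$ are at most $Qp^{(k+1)\gamma+2k}$.
\end{lemma}

\begin{proof}
Note that $uB=B$. If $\varphi$ is $k$-exceptional, then $\psi(\varphi^u(x))=\chi(u)\psi(R(ux)-R(x))$. So $\varphi^u$ has degree at most $k$.

Conversely, suppose that $\varphi^u$ is the reduction of $\sum_{i=0}^k\alpha_ix^i$. Put
\[
R(x)=\sum_{i=1}^k\frac{\alpha_i}{u^i-1}\,x^i,\qquad\theta=\psi(\varphi-R).
\]
Then $\theta(ux)=\psi(\alpha_0)\theta(x)$. The element $u$ topologically generates $1+p^\gamma\Z_p\cong\Z_p$. So there is a continuous character $\chi$ of $\Z_p^\times$ with $\chi(u)=\psi(\alpha_0)$, and its conductor is at most $p^\gamma\max(1,|\alpha_0|_p)$. The continuous function $\theta/\chi$ is invariant under multiplication by $u$, so it is constant on $B$.

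If $D_1(\varphi,B)\leqslant Q$, then all values of $\varphi^u$ have order at most $Q$. By \eqref{eq:newton} we can take $|\alpha_i|_p\leqslant Qp^{k\gamma+k}$. The bounds follow, since $\ord(u^i-1)=\gamma+\ord(i)$.
\end{proof}

\subsection{Polynomial phases}
We need two standard facts \cite[Proposition 4.3 and Lemma 4.5]{GT}. Let $P=\sum_{i\leqslant d}\alpha_ix^i\in\R[x]$ and $0<\eta\leqslant1/2$. In this subsection, all exponents $O(1)$ depend only on $d$, and $C_d$ denotes a sufficiently large such exponent.
\begin{itemize}
\item[(W1)] If $|\sum_{m\leqslant M}e(P(m))|\geqslant\eta M$, then there is a positive integer $r\leqslant\eta^{-O(1)}$ with $\|r\alpha_i\|_{\R/\Z}\leqslant\eta^{-O(1)}M^{-i}$ for $1\leqslant i\leqslant d$.
\item[(W2)] Let $\varepsilon,1/L\leqslant\eta^{C_d}$. If $\|P(n)\|_{\R/\Z}\leqslant\varepsilon$ for at least $\eta L$ positive integers $n\leqslant L$, then there is a positive integer $r\leqslant\eta^{-O(1)}$ with $\|r\alpha_i\|_{\R/\Z}\leqslant\varepsilon\eta^{-O(1)}L^{-i}$ for $1\leqslant i\leqslant d$.
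\end{itemize}

The following consequence is Vinogradov's bilinear estimate. We argue as Green and Tao do in \cite[\S3]{GT2}.

\begin{lemma}\label{lem:poly}
Suppose that $\cB(e(P))\geqslant\eta$ and $M,L\geqslant\eta^{-C_d}$. Then there is a positive integer $r\leqslant\eta^{-O(1)}$ such that $\|r\alpha_i\|_{\R/\Z}\leqslant\eta^{-O(1)}(ML)^{-i}$ for $1\leqslant i\leqslant d$.
\end{lemma}

\begin{proof}
Let $K(n,n')$ be the sum of $e(P(mn)-P(mn'))$ over $1\leqslant m\leqslant\min(M,N/n,N/n')$. Two applications of the Cauchy--Schwarz inequality give
\[
\sum_{n,n'\leqslant L}|K(n,n')|^2\geqslant\eta^4M^2L^2.
\]
So for some $n'$ there are at least $\eta^4L/2$ values of $n$ with $|K(n,n')|\geqslant\eta^2M/2$. For these $n$ the sum has at least $\eta^2M/2$ terms. By (W1) and the pigeonhole principle, there is a single $r_0\leqslant\eta^{-O(1)}$ such that
\[
\|r_0\alpha_i(n^i-n'^i)\|_{\R/\Z}\leqslant\eta^{-O(1)}M^{-i}\qquad(1\leqslant i\leqslant d)
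\]
for at least $\eta^{O(1)}L$ values of $n$. For each $i$, (W2) now gives $r_i\leqslant\eta^{-O(1)}$ with $\|r_ir_0\alpha_i\|_{\R/\Z}\leqslant\eta^{-O(1)}(ML)^{-i}$. Take $r=r_0r_1\cdots r_d$.
\end{proof}

\subsection{The proof of Theorem B}
We first prove a dichotomy for a single phase. Applying Lemma \ref{lem:weyl} directly in degree $k$ would require one of $M,L$ to exceed $Q^{1/(k+1)}$. To get a condition on the product $ML$ instead, we apply it in degree $2k+1$ and then lower the degree with Lemma \ref{lem:poly}.

\begin{proposition}\label{prop:dich}
There is an integer $c=c(k)\geqslant1$ with the following property. Let $\varphi$ be a phase on $S\times\Z_p$, let $s\in S$ and let $w\geqslant2k+2$. For all but $O(1)$ of the balls $B\subseteq\Z_p^\times$ of radius $w$ with $D_1(\varphi_s,B)\leqslant Q$, one of the following holds:
\begin{itemize}
\item[(i)] $\varphi_s$ is $k$-exceptional on every sub-ball of $B$ of radius $cw$;
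\item[(ii)] $\cB(\mathbf 1_B\,\psi(\varphi_s))\ll p^{-2w}$ for all $M,L,N$ with $E\leqslant p^{-cw}$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $d=2k+1$, $W=4w/\delta_d$ and $G=\mathbf 1_B\,\psi(\varphi_s)$. The integer $c$ will be taken large in terms of $k$.

By Proposition \ref{prop:regular}, we may assume that $\varphi_s$ is locally constant on $B$. For $j\in\{k,d\}$, consider the following condition on $(s,x,\gamma)$: there is a unit $u$ with $\ord(u-1)=\gamma$ such that $\varphi_s^u$ has degree at most $j$ on $B_\gamma(x)$. This condition is definable. By Lemmas \ref{lem:const} and \ref{lem:exc}, after excluding $O(1)$ further balls we may assume:
\begin{itemize}
\item[$(*)$] for each $\gamma\geqslant w$ and $j\in\{k,d\}$, the map $\varphi_s$ is $j$-exceptional either on all or on none of the sub-balls of $B$ of radius $\gamma$.
\end{itemize}
Let $E\leqslant p^{-cw}$. By symmetry we may suppose that $M\geqslant L$. Then $Q^{1/(d+1)}\leqslant E^{1/2}M$.

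\medskip
\textbf{Case 1:} \emph{$\varphi_s$ is not $d$-exceptional on the sub-balls of radius $4W$.}

Let $n,n'$ be prime to $p$, put $u=n/n'$, and suppose that $\gamma=\ord(u-1)$ lies in $[3W,4W]$. By Lemma \ref{lem:exc}, $\varphi_s^u$ has degree at most $d$ on no sub-ball of radius $\gamma$, and hence on none of radius $3W$. Also $D_1(\varphi_s^u,B)\leqslant Q$. By Proposition \ref{prop:regular}, with $(s,u)$ as the parameter, $\varphi_s^u$ is $(d+2)$-regular on all but $O(1)$ balls of radius $W$. The map $x\mapsto\varphi_s^u(n'x)$ has the same three properties on $n'^{-1}B$, and
\[
G(mn)\overline{G(mn')}=\mathbf 1_B(n'm)\,\psi(\varphi_s^u(n'm)).
\]
Apply Lemma \ref{lem:weyl}, with $(d,W,W)$ in place of $(k,\beta,w)$, on each regular ball of radius $W$. Estimate the other balls trivially. For every interval $I\subseteq[1,M]$, this gives
\begin{equation}\label{eq:offdiag}
\sum_{m\in I}G(mn)\overline{G(mn')}\ll Mp^{-\delta_dW}+Q^{1/(d+1)}p^{3W}\ll Mp^{-4w}.
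\end{equation}

Let $b^{(t)}$ be the restriction of $b$ to the class $t$ modulo $p^{3W}$, and let $\Sigma_t$ be the bilinear sum formed with $a$ and $b^{(t)}$. Since $L\geqslant p^{4W}$, each such class contains $O(Lp^{-3W})$ integers up to $L$. Of these, $O(Lp^{-4W})$ are congruent to a given $n$ modulo $p^{4W}$. Apply the Cauchy--Schwarz inequality in $m$. Use the trivial bound $M$ for pairs $n\equiv n'\bmod p^{4W}$, and use \eqref{eq:offdiag} for the other pairs. Since $2|b_nb_{n'}|\leqslant|b_n|^2+|b_{n'}|^2$, we get
\[
|\Sigma_t|^2\ll\|a\|_2^2\,\|b^{(t)}\|_2^2\,ML\,p^{-3W}\big(p^{-4w}+p^{-W}\big).
\]
Finally $\sum_t\|b^{(t)}\|_2\leqslant p^{3W/2}\|b\|_2$. Hence $\cB(G)\ll p^{-2w}$.

\medskip
\textbf{Case 2:} \emph{$\varphi_s$ is $d$-exceptional on the sub-balls of radius $4W$.}

Suppose that $\cB(G)>p^{-2w}$. We show that (i) holds. Some sub-ball $B'$ of radius $4W$ satisfies $\cB(\mathbf 1_{B'}G)\geqslant p^{-5W}$. On $B'$, write $G$ as a constant times $\chi\,\psi(R)$, with the bounds of Lemma \ref{lem:exc}. We may take the coefficients $\alpha_i$ of $R$ in $\Z[1/p]$. Their denominators are at most $Qp^{(4d+6)W}$.

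Remove $\chi$ and expand $\mathbf 1_{B'}$ by \eqref{eq:indicator}. We find $P\in\R[x]$ such that $\cB(e(P))\geqslant p^{-5W}$ and $P-R$ has degree at most $1$. Lemma \ref{lem:poly} gives an integer $c_1=c_1(k)\geqslant4$ and a positive integer $r\leqslant p^{c_1W}$ such that
\[
\|r\alpha_i\|_{\R/\Z}\leqslant p^{c_1W}(ML)^{-i}\leqslant p^{c_1W}E/Q\qquad(k+1\leqslant i\leqslant d).
\]
If $c$ is large enough, the right-hand side is smaller than the reciprocal of the denominator of $\alpha_i$. Therefore $r\alpha_i\in\Z$, and the denominator of $\alpha_i$ divides $p^{c_1W}$.

So the terms of $R$ of degree greater than $k$ are constant modulo $\Z_p$ on balls of radius $c_1W$. For $cw\geqslant c_1W$, the map $\varphi_s$ is thus $k$-exceptional on the sub-balls of $B'$ of radius $cw$. Now $(*)$ gives (i).
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $w\geqslant2k+2$. Apply Proposition \ref{prop:form}, and then apply Proposition \ref{prop:dich} to each of the phases $\varphi_i$. This gives a decomposition
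\begin{equation}\label{eq:decomp}
f\,\mathbf 1_{\Z_p^\times}=f_0+f_1+f_2.
\end{equation}
Here $f_0$ is the restriction of $f$ to the $O(1)$ excluded balls of radius $w$ in $\Z_p^\times$. The function $f_1$ is the sum of the terms $c_i\mathbf 1_B\,\psi(\varphi_{i,s})$ that satisfy (i), and $f_2$ is the sum of the remaining terms. All three functions are $O(1)$, and the decomposition does not depend on $M,L,N$.

Suppose that $E\leqslant p^{-cw}$. For each $n$ prime to $p$, we have $f_0(mn)\neq0$ for only $O(Mp^{-w})$ integers $m\leqslant M$. So $\cB(f_0)\ll p^{-w/2}$ by the Cauchy--Schwarz inequality. For a term of $f_1$, part (b) of Proposition \ref{prop:form} and \eqref{eq:indicator} give $|c_i|\leqslant p^{cw}\cor_k^\times(f)$. So $\cB(f_1)\ll p^{cw}\cor_k^\times(f)$. Since $f_2$ has $O(p^w)$ terms,
\begin{equation}\label{eq:f2}
\cB(f_2)\ll p^{-w}\qquad\text{whenever }E\leqslant p^{-cw}.
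\end{equation}
Put $\varepsilon=\cor_k^\times(f)+E$ and take $w$ largest with $p^{(c+1)w}\varepsilon\leqslant1$. If $w<2k+2$, the theorem is trivial. Otherwise $\cB(f)\ll p^{-w/2}\ll\varepsilon^{1/(2c+2)}$.
\end{proof}

\section{Orthogonality to the M\"obius function}\label{sec:D}

\subsection{The exceptional terms}
We use two results on multiplicative functions $g$ with $|g|\leqslant1$. In both, $\eta>0$ is fixed, $N$ is large in terms of $\eta$, and the implied constants depend only on $\eta$. The letter $q$ denotes a prime.
\begin{itemize}
\item[(K)] \emph{K\'atai's criterion} (\cite{Kat}, in the form of \cite[Lemma 3.1]{FH}). If $|G|\leqslant1$ and $|\sum_{m\leqslant N}g(m)G(m)|\geqslant\eta N$, then there are primes $q<q'\ll1$ with $|\sum_{m\leqslant N/q'}G(qm)\overline{G(q'm)}|\gg N$.
\item[(H)] \emph{Hal\'asz's theorem} \cite[\S III.4.3]{Ten}. If $|\sum_{m\leqslant N}g(m)|\geqslant\eta N$, then there is a real $t\ll1$ with $\sum_{q\leqslant N}(1-\operatorname{Re}g(q)q^{-it})/q\ll1$.
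\end{itemize}

\begin{lemma}\label{lem:mob}
Fix $k$ and $A$. Then $\sum_{m\leqslant N}\mu(m)\chi(m)e(P(m))=o(N)$, uniformly over all $P\in\R[x]$ of degree at most $k$ and all Dirichlet characters $\chi$ modulo a power of $p$ not exceeding $N^A$.
\end{lemma}

\begin{proof}
Suppose that the sum has absolute value at least $\eta N$ along a sequence of triples $(N,\chi,P)$ with $N\to\infty$. Implied constants may depend on $\eta$.

Write $P=\sum\alpha_ix^i$. By (K) and (W1), there is a positive integer $r\ll1$ with $\|r\alpha_i\|_{\R/\Z}\ll N^{-i}$ for $1\leqslant i\leqslant k$. So $e(P)$ is the product of an $r$-periodic function and a function of bounded total variation on $[1,N]$. By partial summation, there are $b$ and $x\leqslant N$ with
\[
\Big|\sum_{m\leqslant x,\ m\equiv b\bmod r}\mu(m)\chi(m)\Big|\gg N.
\]
Factor $\gcd(b,r)$ out of $m$ and expand in Dirichlet characters. We obtain a character $\chi'$ modulo $r$ and a number $y$ with $N\ll y\leqslant N$, such that $|\sum_{m\leqslant y}\mu(m)\chi(m)\chi'(m)|\gg y$. By the prime number theorem in progressions, the conductor of $\chi$ must tend to infinity.

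Apply (H), and put $j=2\,r!$. For $|z|=1$ we have $1-\operatorname{Re}z^j\leqslant j^2(1-\operatorname{Re}z)$. Taking $z=-\chi(q)\chi'(q)q^{-it}$, we get
\[
\sum_{q\leqslant N}\frac{1-\operatorname{Re}\chi^j(q)q^{-ijt}}{q}\ll1.
\]
The Euler product then gives
\begin{equation}\label{eq:L}
\big|L(1+1/\log N+ijt,\ \chi^j)\big|\gg\log N.
\end{equation}

The conductor of $\chi^j$ also tends to infinity. On each ball $B\subseteq\Z_p^\times$ of radius $2$, the character $\chi^j$ is a constant times $\psi(z\log_B)$, with $|z|_p$ equal to this conductor. Fix $\varepsilon>0$. Apply Theorem A in the sub-analytic structure, with a degree $k'$ such that $A/(k'+1)<\varepsilon$. By Proposition \ref{prop:analytic}(i), we get $\sum_{m\leqslant x}\chi^j(m)=o(x)$, uniformly for $x\geqslant N^\varepsilon$. By partial summation, the left-hand side of \eqref{eq:L} is $\ll(\varepsilon+o(1))\log N$, with an implied constant independent of $\varepsilon$. For small $\varepsilon$ this is a contradiction.
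\end{proof}

\subsection{The proof of Theorem D}

\begin{proof}[Proof of Theorem D]
We have $\mu(pm)=-\mu(m)$ if $p\nmid m$, and $\mu(pm)=0$ otherwise. By treating both $F(s,x)$ and $F(s,px)$, we may therefore restrict the sum to integers prime to $p$.

Choose $k\geqslant2A$, so that $Q^{1/(k+1)}\leqslant N^{1/2}$. Fix a large integer $w$ and use the decomposition \eqref{eq:decomp}. We let $N\to\infty$ with $w$ fixed. The function $f_0$ contributes $O(Np^{-w})$.

On each ball of radius $cw$, the function $f_1$ is a sum of $O(1)$ terms $\chi\,\psi(R)$ with bounded coefficients, where $\deg R\leqslant k$. By Lemma \ref{lem:exc}, we may assume that the conductors are at most $N^{A+1}$ for large $N$. By \eqref{eq:indicator} and Lemma \ref{lem:mob}, the contribution of $f_1$ is $o(N)$, uniformly in $f$.

For $f_2$ we use the argument of K\'atai. Put $U=3p^{cw}$. Let $\omega(m)$ be the number of primes $q\in(U,U^w]$ that divide $m$, and let
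\[
H=\sum_{U<q\leqslant U^w}\frac1q=\log w+O(1).
\]
The Tur\'an--Kubilius inequality gives $\sum_{m\leqslant N}|\omega(m)-H|\ll N\sqrt H$. Since $\mu(qm)=-\mu(m)$ unless $q\mid m$, it follows that
\[
\sum_{m\leqslant N}\mu(m)f_2(m)=-\frac1H\sum_{U<q\leqslant U^w}\ \sum_{m\leqslant N/q}\mu(m)f_2(qm)+O\Big(\frac N{\sqrt H}\Big).
\]
Split the primes into $O(w^2)$ ranges $L/2<q\leqslant L$ with $U\leqslant L\leqslant2U^w$, and put $M=2N/L$. For large $N$ we have
\[
E\leqslant N^{-1/2}+L/N+1/U\leqslant p^{-cw}.
\]
So by \eqref{eq:f2}, each range contributes $O(Np^{-w})$. Altogether,
\[
\limsup_{N\to\infty}\ \sup_f\ \frac1N\Big|\sum_{m\leqslant N,\ p\nmid m}\mu(m)f(m)\Big|\ll\frac1{\sqrt{\log w}}+w^2p^{-w}.
\]
Letting $w\to\infty$ completes the proof.
\end{proof}

\section{Equidistribution at prime arguments}\label{sec:equi}

We identify $\T$ with the subgroup $\Z[1/p]/\Z$ of $\R/\Z$.

\begin{corollary}\label{cor:equi}
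Let $B\subseteq\Z_p^\times$ be a ball of radius at least $2$, and let $g_1,\dots,g_r$ be analytic on $B$. Suppose that no non-trivial integer combination of the $g_i$ lies in $\Q_p\log_B+\Q_p[x]$. Fix $\varepsilon>0$. Then the points
\[
\big(g_1(q)/Q,\dots,g_r(q)/Q\big)\in\T^r,\qquad q\in B\text{ prime},\quad q\leqslant Q^\varepsilon,
\]
become equidistributed in $(\R/\Z)^r$ as $Q\to\infty$ through powers of $p$.
\end{corollary}

\begin{proof}
Let $g$ be a non-trivial integer combination of the $g_i$. The functions $f=\mathbf 1_B\,\psi(g/Q)$ are specializations, of modulus $O(Q)$, of a single function in the sub-analytic structure. Choose $k$ with $1/(k+1)<\varepsilon$. By Proposition \ref{prop:analytic}(ii) and Theorem C, the sum of $\Lambda(m)f(m)$ over $m\leqslant Q^\varepsilon$ is $O(Q^{\varepsilon-\eta})$ for some $\eta>0$. The result follows from the prime number theorem in progressions and Weyl's criterion.
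\end{proof}

\begin{example}
Let $V\in\Z[x]$ have degree at least $2$, and suppose that $V$ permutes $\Z/Q\Z$ in a single cycle for every power $Q$ of $p$. For $p=2$ one can take $V=2x^2+3x+1$. Let $v_m=V^{\circ m}(0)$. We claim that, for every $\varepsilon>0$, the fractions $v_q/Q$ with $q\leqslant Q^\varepsilon$ prime become equidistributed modulo $1$.

Fix $b$ prime to $p$ with $0<b<p^4$. In the coordinate $y$ given by $x=v_b+p^2y$, the iterate $V^{\circ p^4}$ is an integer polynomial that is affine modulo $p^2$. It induces the identity on $\Z/p^2\Z$, so it is congruent to $y$ modulo $p^2$. By Poonen's interpolation theorem \cite{Poo}, the iterates of such a polynomial depend analytically on their index. Hence $m\mapsto v_m$ extends to an analytic function $g$ on $B=b+p^4\Z_p$. This function is non-constant, and
\[
g(x+p^4)=V^{\circ p^4}(g(x)).
\]
Suppose that $g=z\log_B+R$ with $R\in\Q_p[x]$. If $z=0$, the two sides have different degrees. If $z\neq0$, the right-hand side is a polynomial in $\log_B$ of some degree $D\geqslant2$, with coefficients in $\Q_p[x]$ and constant leading coefficient. In its derivative, the coefficient of $\log_B^{D-1}$ has a pole at $0$, so it is non-zero. But the derivative of the left-hand side is a rational function, and $\log_B$ is transcendental over $\Q_p(x)$. Both cases are therefore impossible, and Corollary \ref{cor:equi} proves the claim.
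\end{example}

\begin{thebibliography}{99}

\bibitem{CCL}
{\sc Chambille, S., Cubides Kovacsics, P., and Leenknegt, E.}
Exponential-constructible functions in $P$-minimal structures.
arXiv preprint, 2018.

\bibitem{Clu}
{\sc Cluckers, R.}
Presburger sets and $P$-minimal fields.
{\em J. Symbolic Logic 68} (2003).

\bibitem{CHRV}
{\sc Cluckers, R., Halupczok, I., Rideau-Kikuchi, S., and Vermeulen, F.}
Hensel minimality II: Mixed characteristic and a diophantine application.
arXiv:2104.09475.

\bibitem{CL}
{\sc Cluckers, R., and Loeser, F.}
Constructible exponential functions, motivic Fourier transform and transfer principle.
{\em Ann. of Math. 171} (2010).

\bibitem{CD}
{\sc Cubides Kovacsics, P., and Delon, F.}
Definable completeness of $P$-minimal fields and applications.
{\em J. Math. Log. 22} (2022); arXiv:2007.07521.

\bibitem{DH}
{\sc Darni\`ere, L., and Halupczok, I.}
Cell decomposition and classification of definable sets in $p$-optimal fields.
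{\em J. Symbolic Logic 82} (2017).

\bibitem{Den}
{\sc Denef, J.}
On the evaluation of certain $p$-adic integrals.
In {\em S\'eminaire de th\'eorie des nombres, Paris 1983--84}, Progr. Math. 59, Birkh\"auser, 1985.

\bibitem{DHM}
{\sc van den Dries, L., Haskell, D., and Macpherson, D.}
One-dimensional $p$-adic subanalytic sets.
{\em J. London Math. Soc. 59} (1999).

\bibitem{FKM2}
{\sc Fouvry, \'E., Kowalski, E., and Michel, P.}
An inverse theorem for Gowers norms of trace functions over $\mathbb F_p$.
{\em Math. Proc. Cambridge Philos. Soc. 155} (2013).

\bibitem{FKM}
{\sc Fouvry, \'E., Kowalski, E., and Michel, P.}
Algebraic trace functions over the primes.
{\em Duke Math. J. 163} (2014).

\bibitem{FH}
{\sc Frantzikinakis, N., and Host, B.}
Higher order Fourier analysis of multiplicative functions and applications.
{\em J. Amer. Math. Soc. 30} (2017).

\bibitem{Gal}
{\sc Gallagher, P. X.}
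Primes in progressions to prime-power modulus.
{\em Invent. Math. 16} (1972).

\bibitem{GT}
{\sc Green, B., and Tao, T.}
The quantitative behaviour of polynomial orbits on nilmanifolds.
{\em Ann. of Math. 175} (2012).

\bibitem{GT2}
{\sc Green, B., and Tao, T.}
The M\"obius function is strongly orthogonal to nilsequences.
{\em Ann. of Math. 175} (2012).

\bibitem{HM}
{\sc Haskell, D., and Macpherson, D.}
A version of o-minimality for the $p$-adics.
{\em J. Symbolic Logic 62} (1997).

\bibitem{IK}
{\sc Iwaniec, H., and Kowalski, E.}
{\em Analytic Number Theory}.
Amer. Math. Soc., 2004.

\bibitem{Joh}
{\sc Johnson, W.}
Generic differentiability and $P$-minimal groups.
arXiv:2404.17234.

\bibitem{Kat}
{\sc K\'atai, I.}
A remark on a theorem of H. Daboussi.
{\em Acta Math. Hungar. 47} (1986).

\bibitem{KL}
{\sc Kuijpers, T., and Leenknegt, E.}
Differentiation in $P$-minimal structures and a $p$-adic local monotonicity theorem.
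{\em J. Symbolic Logic 79} (2014).

\bibitem{LSZ}
{\sc Liu, K., Shparlinski, I. E., and Zhang, T.}
Cancellations between Kloosterman sums modulo a prime power with prime arguments.
{\em Mathematika 65} (2019).

\bibitem{Mil}
{\sc Mili\'cevi\'c, D.}
Sub-Weyl subconvexity for Dirichlet $L$-functions to prime power moduli.
{\em Compos. Math. 152} (2016).

\bibitem{Pas}
{\sc Pas, J.}
Cell decomposition and local zeta functions in a tower of unramified extensions of a $p$-adic field.
{\em Proc. London Math. Soc. 60} (1990).

\bibitem{Poo}
{\sc Poonen, B.}
$p$-adic interpolation of iterates.
{\em Bull. London Math. Soc. 46} (2014).

\bibitem{Pos}
{\sc Postnikov, A. G.}
On Dirichlet $L$-series with the character modulus equal to the power of a prime number.
{\em J. Indian Math. Soc. 20} (1956).

\bibitem{Ten}
{\sc Tenenbaum, G.}
{\em Introduction to Analytic and Probabilistic Number Theory}, 3rd ed.
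Amer. Math. Soc., 2015.

\end{thebibliography}

\end{document}
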